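# The second moment method for detection is tight up to a factor of two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard way to prove that a planted structure cannot be detected is to bound the second moment of a likelihood ratio. We prove a converse. For an arbitrary family of sets planted in a random set, and for an arbitrary set of signals in Gaussian noise, divergence of the best second moment at signal-to-noise ratio $\lambda$ implies strong detection at $(2+\varepsilon)\lambda$. The constant $2$ is optimal.

This determines the detection threshold of every graph planted in $G(n,p)$ up to an absolute constant, with or without matching the expected edge counts. For general set families it gives a detection analogue of the fractional Kahn–Kalai theorem, with no logarithmic loss. We also prove versions for arbitrary priors, for bounded product alternatives, and for low-degree polynomials.

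## 1. Introduction

### 1.1 The problem

Let $Q$ be a null distribution and let $(P_x)_{x\in\mathcal X}$ be alternatives with likelihood ratios $L_x=dP_x/dQ\in L^2(Q)$. The minimax risk is
$$R=\inf_\psi\Big(\mathbb E_Q\psi+\sup_{x}\mathbb E_x(1-\psi)\Big),$$
where $\psi$ ranges over tests with values in $[0,1]$. For a prior $\nu$, let $P_\nu$ be the mixture and $L_\nu$ its likelihood ratio. Put
$$R_\nu=1-d_{\rm TV}(P_\nu,Q),\qquad M_\nu=\mathbb E_QL_\nu^2=\mathbb E_{x,x'\sim\nu}\langle L_x,L_{x'}\rangle,\qquad M=\inf_\nu M_\nu,$$
where the infimum is over finitely supported priors.

The second moment method [3, 10] is the bound
$$R\ \ge\ R_\nu\ \ge\ \max\Big\{\frac1{1+M_\nu},\ 1-\frac12\sqrt{M_\nu-1}\Big\}.\tag{1}$$
The first term follows from $R_\nu=\mathbb E_{P_\nu}\min(1,1/L_\nu)\ge \mathbb E_{P_\nu}(1+L_\nu)^{-1}$ and Jensen's inequality. The second follows from Cauchy–Schwarz.

We study two main models.

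**(P) Planted sets.** Here $\mathcal X$ is a family of subsets of a finite set $V$, and $0<p\le q<1$. Under $Q$ we observe a random set containing each element independently with probability $q$. Under $P_H$ we observe the union of $H$ with a $p$-random set. Put
$$\lambda=\frac{1-q}{q},\qquad \delta=\frac{q-p}{1-p},\qquad h_i=\frac{\mathbf 1_{i\in H}-\delta}{1-\delta}.$$
When $\lambda$ varies, $\delta$ is held fixed. Direct computation gives
$$\langle L_H,L_{H'}\rangle=\prod_{i\in V}(1+\lambda h_ih_i').\tag{2}$$
The *standard* model has $q=p$, and then (2) equals $(1+\lambda)^{|H\cap H'|}$. The *edge-matched* model of [1] has $\delta=|H|/|V|$, so the expected size of the observation is the same under both hypotheses.

**(G) Gaussian signals.** Here $\mathcal X\subseteq\mathbb R^N$ is arbitrary, $Q=N(0,I)$ and $P_x=N(\sqrt\lambda\,x,I)$. Then $\langle L_x,L_{x'}\rangle=e^{\lambda\langle x,x'\rangle}$.

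Suppose a group of permutations of $V$, or a compact group of orthogonal maps, acts transitively on $\mathcal X$. By averaging and convexity, $R=R_\mu$ and $M=M_\mu$ for the uniform prior $\mu$. This covers a uniformly random copy of a fixed graph.

### 1.2 Previous work

Addario-Berry, Angel, Lugosi, Rácz and Schramm [1] showed that perfect matchings and uniform spanning trees have threshold $n^{-1/2}$ in the edge-matched model. Related results for matchings are due to Janson [11], Wee and Mao [20], and Villani and Yang [19].

For arbitrary planted graphs, the most general results we know are those of Elimelech and Huleihel [7]. They characterize detection for constant edge probabilities, using the edge count, the maximum degree and a scan. In sparse regimes their bounds match for many graphs but, as they note, not in general.

In Gaussian noise, Addario-Berry, Broutin, Devroye and Lugosi [2] posed the problem of finding the order of the critical signal strength for a general class of sets. Their general upper and lower bounds do not match. Choi, Patil and Rinaldo [6] recently treated several further classes.

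The usual approach pairs (1) with a test designed for the problem at hand. A large second moment can be caused by rare events, which is why conditioning is often needed [4, 17]. To our knowledge, no general converse to (1) was known, even up to a constant factor in $\lambda$.

### 1.3 Results

**Theorem 1.** *Consider model (G), or model (P) with $q=p$ or $q\le1/3$. For every nonempty $\mathcal X$ and every $s\in(0,1)$,*
$$\frac1{1+M(\lambda)}\ \le\ R(\lambda)\ \le\ M\!\left(\frac{s\lambda}2\right)^{-(1-s)}.$$
*In neither model can the constant $2$ be replaced by a smaller one.*

Along any sequence of problems, strong detection ($R\to0$) therefore requires $M(\lambda)\to\infty$. It is possible as soon as $M((\frac12-\varepsilon)\lambda)\to\infty$. By (1), the same statements hold for weak detection, with "$\to\infty$" replaced by "is bounded away from $1$".

**Set families.** A *fractional cover* of a family $\mathcal F$ of nonempty sets is a system of weights $c_S\ge0$ with $\sum_{S\subseteq H}c_S\ge1$ for all $H\in\mathcal F$. Talagrand's fractional expectation threshold [18] is the largest $r$ for which some fractional cover satisfies $\sum_S c_Sr^{|S|}\le\frac12$. It determines the threshold for *containing* a member of $\mathcal F$ up to a logarithmic factor [8]; see also [16].

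Detection is governed by the squared weights. Define
$$r_2(\mathcal F)=\max\Big\{r:\ \sum_Sc_S^2\,r^{|S|}\le\tfrac12\ \text{ for some fractional cover } c\Big\}.$$

**Corollary 2.** *In the standard model, let $p_{\rm det}=\sup\{p:R\le\frac12\}$. Then*
$$\frac{r_2(\mathcal F)}{12}\ \le\ \frac{p_{\rm det}}{1-p_{\rm det}}\ \le\ r_2(\mathcal F).$$

**Graphs.** Plant a uniformly random copy of a graph $H$ in $K_n$. Define
$$W_k=\sum_{|S|=k}\Big(\mathbb E\prod_{e\in S}h_e\Big)^2,\qquad w(H)=\max_{k\ge1}W_k^{1/k},$$
where $S$ ranges over sets of edges of $K_n$. Let $N(F,G)$ be the number of copies of $F$ in $G$. In the standard model,
$$W_k=\sum_{F:\ e(F)=k}\frac{N(F,H)^2}{N(F,K_n)},\tag{3}$$
summed over isomorphism types of subgraphs of $H$ without isolated vertices.

**Corollary 3.** *For every graph $H$, the detection threshold for the odds $q/(1-q)=1/\lambda$ is $w=w(H)$, up to an absolute constant. Precisely:*

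- *$R\ge1-\sqrt{\lambda w}$ if $\lambda w\le\frac12$;*
- *$R\le 2/\sqrt{\lambda w}$ if $q=p$ or $q\le\frac13$;*
- *$R\le16/\sqrt{\lambda w}$ for all $q$, provided $\delta\le\frac12$.*

The sum in (3) is essential. Section 6 gives a graph for which keeping only the largest term yields the wrong power of $n$.

**Arbitrary priors.** For a prior without symmetry, a rare set of signals may dominate $M_\mu$. Up to the factor $2$, this is the only obstruction.

**Theorem 4.** *In the setting of Theorem 1, let $\mu$ be any prior and let $0<t<R_\mu(\lambda)$. There is a set $A$ of signals such that*
$$\mu(A)\ge\frac{R_\mu(\lambda)-t}{1-t},\qquad M_{\mu(\cdot\mid A)}\!\left(\frac{s\lambda}2\right)\le\frac{t^{-1/(1-s)}}{\mu(A)} .$$

Conversely, $R_\mu\ge\mu(A)R_{\mu(\cdot\mid A)}$ for every $A$, and (1) applies to the conditioned prior.

In particular, suppose $d_{\rm TV}(P_\mu,Q)\to0$ at $\lambda$. Letting $t\to1$ slowly, we find a set of signals of probability $1-o(1)$ on which the second moment at $(\frac12-\varepsilon)\lambda$ is $1+o(1)$. It is known that conditioning on an event involving the observation can always achieve this [9]. Conditioning on the signal alone has the advantage of preserving the explicit overlap formula for $M_\nu$.

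**Other noise models and low degree.** We also treat a third model.

**(B) Bounded product alternatives.** Let $Q=\bigotimes_iQ_i$ have full support on a finite product space, and fix $B\ge1$. Let $P_x=\bigotimes_iP_{x,i}$, where each $P_{x,i}$ either is a point mass or satisfies $P_{x,i}\le BQ_i$. With $\ell_{x,i}=dP_{x,i}/dQ_i-1$, put
$$M[t]=\inf_\nu\ \mathbb E_{x,x'\sim\nu}\prod_i\big(1+t\langle\ell_{x,i},\ell_{x',i}\rangle\big).$$
Thus $M[1]=M$. Model (B) includes planted subgraphs whose edges have probability at most $B$ times the ambient one. It also includes (P), for all $q$, with $B=1/(1-\delta)$ and $M[t]=M(t\lambda)$.

Let $M^{\le D}$ be defined like $M$, with the likelihood ratio replaced by its projection onto polynomials of degree at most $D$. In (B), these are sums of functions of at most $D$ coordinates, and $M^{\le D}[t]$ keeps the terms of degree at most $D$ in $t$. For transitive $\mathcal X$, this is the squared norm of the low-degree likelihood ratio [12].

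**Theorem 5.** *Let $s\in(0,1)$.*

*(a) In model (B), $R\le M[s^2/(16B^2)]^{-(1-s)}$.*

*(b) In model (G), thresholding some polynomial of degree at most $2D$ gives a test with worst-case risk at most $2M^{\le D}(s\lambda/2)^{-(1-s)}$. The same holds in model (B) with $M^{\le D}[s^2/(16B^2)]$ in place of $M^{\le D}(s\lambda/2)$.*

So a diverging low-degree norm always yields a low-degree test after a constant-factor increase in signal. We do not address the cost of computing the polynomial's coefficients.

**Explicit thresholds in the model of [1].**

**Theorem 6.** *Fix $c>0$. Let $H$ be a graph on $n$ vertices whose degrees have mean $d\in[c,1/c]$ and variance $\sigma^2$, with $|\sigma^2-d|\ge c$. Let $U_k$ be the sum in (3) restricted to connected $F$. In the edge-matched model, as $n\to\infty$,*
$$w(H)\asymp\max\Big\{n^{-1/2},\ \max_{k\ge2}U_k^{1/k}\Big\},$$
*with constants depending only on $c$. If $H$ is vertex-transitive of fixed degree $d\ge2$, then*
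$$w(H)\asymp n^{-\alpha},\qquad \alpha=\min\Big\{\frac{v(F)-2}{e(F)}:\ F\subseteq H\text{ connected},\ e(F)\ge2\Big\}.$$

For fixed $r$ and $\ell$, this gives the following thresholds. The first row recovers the matching theorem of [1].

| Planted graph | Threshold for $p$ |
|---|---|
| Perfect matching | $n^{-1/2}$ |
| Hamilton cycle | $n^{-1/2}$ |
| $K_r$-factor, $r\ge3$ | $n^{-2(r-2)/(r(r-1))}$ |
| $\ell$-th power of a Hamilton cycle, $\ell\ge2$ | $n^{-1/\max(3,\ell)}$ |

### 1.4 The method

We add noise to the observation, evaluate the likelihood ratio of the noisier model, square it, and average over the added noise. A large second moment says that this likelihood ratio has a large *mean* under every alternative. Reverse hypercontractivity, applied with the signal held fixed, turns that into a bound on a *negative moment* of the averaged square. The statistic is therefore large with high probability.

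Reverse hypercontractivity is due to Borell [5] and was extended to general product spaces by Mossel, Oleszkiewicz and Sen [14]. Liu, van Handel and Verdú [13] used it to prove converses in information theory. Nagda and Wein [15] also use added noise to turn statistics with large mean into tests. They lose only a factor $1+\varepsilon$, but need additional hypotheses on the model.

## 2. The test

Fix $s\in(0,1)$ and put $\gamma=(1-s)/s$. For $f\ge0$, write $\|f\|_r=(\mathbb Ef^r)^{1/r}$. When $r<0$, this is $0$ if $f$ vanishes with positive probability.

For a pair of random variables $(Y,Y')$ and a function $g$, consider the inequality
$$\big\|\,\mathbb E[g(Y')^2\mid Y]\,\big\|_{-\gamma}\ \ge\ \big(\mathbb E|g(Y')|\big)^2.\tag{$\star$}$$

Now let $Y$ be the observation. Generate $Y'$ from $Y$ by a Markov kernel that does not depend on the hypothesis. Call $g$ *good* if $(\star)$ holds when $Y\sim P_x$, for every $x$. Define
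$$\varphi(y)=\mathbb E[g(Y')^2\mid Y=y].$$

**Lemma 7.** *Suppose $g$ is good and $\mathbb E_x|g(Y')|\ge1$ for all $x$. Let $c=\mathbb E_Q\,g(Y')^2<\infty$ and $u=\varphi/c^s$. Then the test $\psi=\min\{1,(1-s)u\}$ has risk at most $c^{1-s}$. The test $\mathbf 1\{u\ge1\}$ has risk at most $2c^{1-s}$.*

*Proof.* We have $\mathbb E_Qu=c^{1-s}$. By $(\star)$, $\mathbb E_xu^{-\gamma}\le c^{s\gamma}=c^{1-s}$ for every $x$. Markov's inequality gives the second claim.

The weighted AM–GM inequality gives $(1-s)u+su^{-\gamma}\ge1$, so $1-\psi\le su^{-\gamma}$. Hence the risk of $\psi$ is at most $(1-s)c^{1-s}+sc^{1-s}$. ∎

To choose $g$, let $Q'$ be the null law of $Y'$, and let $L'_x$ be the likelihood ratio of $Y'$ under $P_x$. Let $g_0$ be the point of least norm in the closed convex hull of $\{L'_x\}$ in $L^2(Q')$. Then $\|g_0\|_2^2=M'$, the least second moment in the noisier model. The least-norm property gives $\langle g_0,L'_x\rangle\ge\|g_0\|_2^2$ for every $x$. Thus $g=g_0/M'$ satisfies
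$$\mathbb E_x\,g(Y')\ge1\ \text{ for all }x,\qquad \mathbb E_Q\,g(Y')^2=1/M'.\tag{4}$$
If this $g$ is good, Lemma 7 gives $R\le (M')^{-(1-s)}$. It remains to find how much noise makes $g$ good.

## 3. The reverse inequalities

### 3.1 Gaussian noise

Borell's inequality [5] states the following. Let $Z,Z'$ be standard Gaussian vectors with correlation $\rho$. If $f\ge0$, $b<a<1$ and $\rho^2\le(1-a)/(1-b)$, then
$$\|\mathbb E[f(Z')\mid Z]\|_b\ge\|f(Z')\|_a .$$

**Lemma 8.** *In model (G), let $Y'=\rho Y+\sqrt{1-\rho^2}\,Z''$, where $Z''$ is an independent standard Gaussian vector and $\rho^2=s/2$. Then $Y'$ follows model (G) with parameter $s\lambda/2$, and every measurable $g$ is good.*

*Proof.* Under $P_x$, we have $Y=\sqrt\lambda x+Z$ and $Y'=\rho\sqrt\lambda x+Z'$, where $Z,Z'$ have correlation $\rho$. Apply Borell's inequality to $f(z)=g(\rho\sqrt\lambda x+z)^2$ with $a=\frac12$ and $b=-\gamma$. Here $(1-a)/(1-b)=s/2$. ∎

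### 3.2 Tensorization

In the discrete models we use the usual tensorization argument, keeping track of a class of allowed functions. For each coordinate $i$, let $\mathcal C_i$ be one of the following:

- the class of all nonnegative functions; or
- for a binary coordinate and a fixed $b\ge1$, the class $\{g:0\le g(0)\le b\,g(1)\}$.

**Lemma 9.** *Let $(Y_i,Y_i')$ be finitely many independent pairs, each taking finitely many values. Suppose that $(\star)$ holds for the $i$-th pair and all functions in $\mathcal C_i$. Then $(\star)$ holds for $(Y,Y')$ and every $g$ that, for each $i$, lies in $\mathcal C_i$ as a function of coordinate $i$ when the others are fixed.*

*Proof.* Use induction on the number of coordinates. Write $Y=(Y_1,U)$ and $Y'=(Y_1',U')$. For fixed $u$, the function
$$g_u(y)=\mathbb E[g(y,U')^2\mid U=u]^{1/2}$$
lies in $\mathcal C_1$, and $\varphi(Y_1,u)=\mathbb E[g_u(Y_1')^2\mid Y_1]$.

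Let $\bar g(u')=\mathbb E\,g(Y_1',u')$. The one-coordinate inequality, followed by Minkowski's inequality, gives
$$\|\varphi(Y_1,u)\|_{-\gamma}\ge\big(\mathbb E\,g_u(Y_1')\big)^2\ge\mathbb E[\bar g(U')^2\mid U=u].$$
The function $\bar g$ satisfies the constraints in the remaining coordinates. Take $\|\cdot\|_{-\gamma}$ over $u$ and apply the induction hypothesis to $\bar g$. ∎

### 3.3 Planted sets

In model (P), obtain $Y'$ by adding each absent element independently with probability $\eta$. This replaces $p,q$ by
$$p'=p+\eta(1-p),\qquad q'=q+\eta(1-q),$$
and preserves $\delta$.

Write $r_p=p/(1-p)$, and similarly for other probabilities. Then $r_{p'}=(r_p+\eta)/(1-\eta)$, and likewise for $q$. Choose $\eta$ so that $r_{q'}=(2/s)r_q$. The new parameter is then $s\lambda/2$. Equivalently,
$$\omega:=1+\frac\eta{r_q}=\frac{2(1-\eta)}s=\frac{2(1+r_q)}{s+2r_q}.\tag{5}$$
Put
$$b=\frac{r_{q'}}{r_{p'}}=\frac{r_q+\eta}{r_p+\eta}.$$

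This noise never deletes an element, and $(\star)$ fails for general functions. It does hold for the functions we need.

**Lemma 10.** *Assume $q=p$ or $q\le1/3$. Let $Y\sim\mathrm{Ber}(p)$ be a single coordinate, with $Y'$ as above. Then $(\star)$ holds whenever $0\le g(0)\le b\,g(1)$.*

*Proof.* We may assume $g(1)=1$ and $g(0)=a\in[0,b]$. Let $u=u(a)=\eta+(1-\eta)a^2$, so that $\varphi(1)=1$ and $\varphi(0)=u$. We must show that
$$\Phi(a):=-\frac1{2\gamma}\log\big(p+(1-p)u^{-\gamma}\big)-\log\big(p'+(1-p')a\big)\ \ge\ 0.$$
We have $\Phi(1)=0$. Since $\gamma+1=1/s$,
$$\Phi'(a)=(1-p')\left[\frac{a}{pu^{1/s}+(1-p)u}-\frac1{p'+(1-p')a}\right].$$
Over a common denominator, the bracket has numerator $p'(a-1)-p(u^{1/s}-1)$. Dividing by $1-p$, we see that $\Phi'(a)$ has the sign of
$$G(a)=(r_p+\eta)(a-1)-r_p\big(u^{1/s}-1\big).$$

The function $G$ is concave, $G(1)=0$, and by (5),
$$G'(1)=r_p+\eta-r_p\omega=\eta(1-r_p/r_q)\ge0.$$
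Hence $G\le0$ on $[0,1]$, and so $\Phi\ge0$ there. If $q=p$, then $b=1$ and the proof is complete.

Now let $p<q\le1/3$. By concavity it suffices to prove $G(b)\ge0$, since then $\Phi$ is nondecreasing on $[1,b]$. We have $G(b)=r_q-r_p\,u(b)^{1/s}$. Let $z=1-r_p/r_q\in(0,1)$, so that $1/b=1-z/\omega$. The required inequality becomes
$$\eta+(1-\eta)(1-z/\omega)^{-2}\le(1-z)^{-s}.$$

Compare power series in $z$. Both sides begin with $1+sz$, by (5). For $j\ge1$, the ratio of the coefficient of $z^{j+1}$ to that of $z^j$ is
$$\frac{j+2}{(j+1)\omega}\ \text{ on the left},\qquad\frac{j+s}{j+1}\ \text{ on the right}.$$
Since $r_q\le\frac12$, equation (5) gives $\omega\ge3/(1+s)\ge(j+2)/(j+s)$. Every coefficient on the left is therefore at most the corresponding one on the right. ∎

**Lemma 11.** *Under the same assumption, every nonnegative linear combination of the likelihood ratios $L'_H$ is good.*

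*Proof.* Each $L'_H$ is a product of one-coordinate factors. Their values at $(0,1)$ are $(0,1/q')$ for $i\in H$, and $\big(\frac{1-p'}{1-q'},\frac{p'}{q'}\big)$ for $i\notin H$. Both satisfy $0\le g(0)\le b\,g(1)$, and nonnegative combinations preserve this condition in each coordinate.

Under any fixed alternative, the pairs $(Y_i,Y_i')$ are independent. On planted coordinates they are constant, so $(\star)$ is an equality. On the others Lemma 10 applies. Conclude by Lemma 9. ∎

### 3.4 Bounded product alternatives

**Lemma 12.** *In model (B), let $\rho=s/(4B)$. Independently for each $i$, let $Y_i'=Y_i$ with probability $\rho$, and otherwise draw $Y_i'$ afresh from $Q_i$. Then every $g$ is good.*

*Proof.* Replace $g$ by $|g|$. By Lemma 9 it suffices to treat one coordinate, with $Y\sim P$ and null law $Q$. If $P$ is a point mass, $(\star)$ is Jensen's inequality. So assume $P\le BQ$, and normalize $\mathbb Eg(Y')=1$.

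Put
$$v=\mathbb E_Q(g-1)^2,\qquad c=(1-\rho)v,\qquad z=\mathbb E[g(Y')-1\mid Y]=\rho\big(g(Y)-\mathbb E_Pg\big).$$
Then $\varphi\ge1+2z+c$, $\mathbb Ez=0$, and $\mathbb Ez^2\le\rho^2Bv$. The law of $Y'$ dominates $P/B$, so $\mathbb E_Pg\le B$. Hence $2z\ge-s/2$.

We have $(1-s/2)^{-\gamma-2}=(1-s/2)^{-1/s-1}\le4$. Taylor's theorem therefore gives
$$(1+t)^{-\gamma}\le1-\gamma t+\frac{2\gamma}{s}t^2\qquad\text{for } t\ge-s/2.$$
Apply this with $t=2z/(1+c)$, and use $8\rho^2B/s=2\rho\le1-\rho$:
$$\mathbb E\varphi^{-\gamma}\le(1+c)^{-\gamma}\Big(1+\frac{8\gamma\rho^2Bv}{s(1+c)^2}\Big)\le(1+c)^{-\gamma}\Big(1+\frac{\gamma c}{1+c}\Big)\le1.$$
The last step uses $(1+c)^\gamma\ge1+\gamma\log(1+c)\ge1+\gamma c/(1+c)$. ∎

## 4. Proofs of the general results

### Proof of Theorem 1

The lower bound is (1). For the upper bound, use the noise of Section 3.1 or 3.3, so that $M'=M(s\lambda/2)$. The function in (4) is good by Lemma 8 or Lemma 11. (In model (P) the family is finite, so $g_0$ is a convex combination of the $L'_H$.) Lemma 7 gives the bound.

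*Optimality in (G).* Take $\mathcal X=\{e_1,\dots,e_k\}$ and $\lambda=\theta\log k$, with $1<\theta<2$. Then $M(t\lambda)\ge k^{t\theta-1}$, which diverges as $k\to\infty$ if $t\theta>1$.

Under $Q$, the likelihood ratio of the uniform prior is $L=k^{-1}\sum_ie^{\sqrt\lambda Z_i-\lambda/2}$. The von Bahr–Esseen inequality [21] says that $\mathbb E|\sum X_i|^r\le2\sum\mathbb E|X_i|^r$ for independent centered $X_i$ and $1\le r\le2$. For $1<r<2/\theta$, it gives
$$\mathbb E_Q|L-1|^r=O\big(k^{(r-1)(r\theta/2-1)}\big)\to0 .$$
Hence $R(\lambda)\to1$. Given $K<2$, choose $s<1$ and $\theta<2$ with $s\theta/K>1$. Then $M(s\lambda/K)\to\infty$ although $R(\lambda)\to1$.

*Optimality in (P).* Take $p=q=\frac12$, so $\lambda=1$. Let $V$ consist of $k$ blocks of size $N$. Put $\tau=\theta\log k$ and $m=\lfloor\sqrt{\tau N}\rfloor$. Let $\mathcal X$ consist of all $m$-sets contained in a single block. Fix $k$ and let $N\to\infty$.

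The overlap of two random $m$-subsets of a block converges in law to $\mathrm{Poisson}(\tau)$. By Fatou's lemma, $\liminf_N M(t)\ge k^{t\theta-1}$.

A block with $X$ observed elements has likelihood ratio $2^m(X)_m/(N)_m$, where $(\cdot)_m$ is the falling factorial. By the central limit theorem, its null law converges to that of $e^{\sqrt\tau Z-\tau/2}$. So $R=\mathbb E_Q\min(1,L)$ converges to its value in the Gaussian example. Now let $k\to\infty$ slowly. ∎

### Proof of Theorem 5

Under the noise of Lemma 12, $Q'=Q$ and $L'_x=\prod_i(1+\rho\ell_{x,i})$. Thus $M'=M[\rho^2]$, and (a) follows from (4) and Lemma 7.

For (b), repeat the construction of (4) with the degree-$D$ projections of the $L'_x$. A polynomial of degree at most $D$ has the same inner product with $L'_x$ as with its projection. We obtain $g$ of degree at most $D$ satisfying (4), with $M'$ replaced by its low-degree version.

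This $g$ is good by Lemma 8 or Lemma 12. Neither noise operator increases degree, so $\varphi$ has degree at most $2D$. Use the threshold test of Lemma 7. ∎

### Proof of Theorem 4

Let $a=\min(1,1/L_\mu)$ and $\alpha(x)=\mathbb E_xa\in[0,1]$. Then $\int\alpha\,d\mu=R_\mu(\lambda)$. Take $A=\{x:\alpha(x)\ge t\}$. The inequality $R_\mu(\lambda)\le\mu(A)+t(1-\mu(A))$ gives the bound on $\mu(A)$.

Let $\nu=\mu(\cdot\mid A)$, $g=L'_\nu$ and $M'=M_\nu(s\lambda/2)$. Assume first that $M'<\infty$. Put $m(x)=\mathbb E_xg(Y')$, so that $\int m\,d\nu=M'$.

The function $g$ is good. When $m(x)>0$, Hölder's inequality and $(\star)$ give
$$\alpha(x)\le\mathbb E_xa^{1-s}\le\big(\mathbb E_x[a\varphi]\big)^{1-s}\big(\mathbb E_x\varphi^{-\gamma}\big)^s\le\left(\frac{\mathbb E_x[a\varphi]}{m(x)^2}\right)^{1-s}.$$
So $\mathbb E_x[a\varphi]\ge t^{1/(1-s)}m(x)^2$ for all $x\in A$. Since $aL_\mu\le1$,
$$M'=\mathbb E_Q\varphi\ \ge\ \int\mathbb E_x[a\varphi]\,d\mu\ \ge\ \mu(A)\,t^{1/(1-s)}\int m^2\,d\nu\ \ge\ \mu(A)\,t^{1/(1-s)}(M')^2 .$$
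This is the claimed bound.

Finiteness of $M'$ is automatic in (P). In (G), apply the argument to $A\cap\{|x|\le j\}$ and let $j\to\infty$, using monotone convergence. ∎

### Proof of Corollary 2

Let $\Psi(H)=(\lambda^{|S|/2}\mathbf 1_{S\subseteq H})_{S\subseteq V}$. Then $\langle\Psi(H),\Psi(H')\rangle=(1+\lambda)^{|H\cap H'|}$. So $M(\lambda)$ is the least squared norm in the convex hull of the vectors $\Psi(H)$.

By Cauchy–Schwarz, any $a$ with $\langle a,\Psi(H)\rangle\ge1$ for all $H$ has $\|a\|^2\ge1/M(\lambda)$. The least-norm point divided by $M(\lambda)$ attains equality and has nonnegative entries. Substituting $c_S=\lambda^{|S|/2}a_S$ gives
$$\frac1{M(\lambda)}=\min_{c\text{ fractional cover}}\ \sum_Sc_S^2\lambda^{-|S|}.$$

Each $M_\nu$ is a nonconstant polynomial in $\lambda$ with nonnegative coefficients and constant term $1$. By compactness of the set of priors, $M$ increases continuously and strictly from $1$ to $\infty$. Also, $M(3\lambda)-1\ge3(M(\lambda)-1)$. In particular $M(1/r_2)=2$ and $M(3/r_2)\ge4$.

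If $\lambda<1/r_2$, then (1) gives $R>\frac12$. If $\lambda=12/r_2$, Theorem 1 with $s=\frac12$ gives $R\le M(3/r_2)^{-1/2}\le\frac12$. ∎

The same argument applies in (G): $M(\lambda)\le2$ implies $R(\lambda)\ge\frac12$, and $M(\lambda)\ge2$ implies $R(12\lambda)\le\frac12$. This determines the critical signal strength of [2] up to an absolute constant for every transitive class, and its minimax version for every class.

### Proof of Corollary 3

Expanding (2) gives $M(\lambda)=1+\sum_{k\ge1}\lambda^kW_k$. If $\lambda w\le\frac12$, then $M(\lambda)-1\le2\lambda w$, and (1) gives the lower bound.

For every $\lambda'>0$ we have $M(\lambda')\ge\lambda'w$. This is trivial if $\lambda'w\le1$, and otherwise follows from the term attaining $w$. Now take $s=\frac12$. Theorem 1 applies with $\lambda'=\lambda/4$. Theorem 5(a), with $B=2$, applies with $\lambda'=\lambda/256$. ∎

## 5. Proof of Theorem 6

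Let $m=e(H)\asymp n$, $N=\binom n2$, and $\xi=m^2/N\asymp1$. Fix one copy $H$ and let $H'$ be a random copy. For an edge set $S$ spanning $v(S)$ vertices, put
$$\pi(S)=\mathbb P(S\subseteq H')=\frac{\mathrm{inj}(S,H)}{(n)_{v(S)}},$$
where $\mathrm{inj}$ counts injective homomorphisms. Then $U_k$ is the sum of $\pi(S)$ over connected $S\subseteq H$ with $k$ edges. Define
$$Z(\kappa)=\mathbb E(1+\kappa)^{|H\cap H'|}=\sum_{S\subseteq H}\kappa^{|S|}\pi(S),\qquad \theta=\max\Big\{n^{-1/2},\max_{k\ge2}U_k^{1/k}\Big\}.$$

**Step 1: removing the centering.** We have $h_e=1$ on $H$ and $h_e=-\beta$ off $H$, where $\beta=m/(N-m)\asymp1/n$. By (2),
$$M(\lambda)=(1-\lambda\beta)^{2m}(1+\lambda\beta^2)^{N-2m}Z(\kappa),\qquad 1+\kappa=\frac{(1+\lambda)(1+\lambda\beta^2)}{(1-\lambda\beta)^2}.$$
For $\lambda\le\sqrt n$, the logarithm of the prefactor is $-\lambda\xi+O(1)$, and $\kappa=\lambda+O((\lambda+\lambda^2)/n)$. Therefore
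$$M(\lambda)\asymp e^{-\kappa\xi}Z(\kappa),\qquad\kappa=(1+o(1))\lambda\qquad(0<\lambda\le\sqrt n).\tag{6}$$

**Step 2: $w=O(\theta)$.** Suppose $S$ has $j$ single-edge components, and its other components have $k$ edges and $v'\le3k/2$ vertices in total. Then $v=v(S)=2j+v'\le n$, so
$$v^2=4j^2+v'(4j+v')\le4j^2+3kn.$$
Using $(n)_v\ge n^ve^{-v^2/n}$ and submultiplicativity of $\mathrm{inj}$ over components, we get
$$\pi(S)\le e^{4j^2/n+3k}\prod_{C\text{ component of }S}\pi(C).$$
The sum of $\pi$ over single edges of $H$ is $\xi$. Summing over all collections of components gives
$$Z(\kappa)\le\Bigg(\sum_{j\le n/2}\frac{(\kappa\xi)^j}{j!}e^{4j^2/n}\Bigg)\exp\Big(\sum_{k\ge2}(e^3\kappa)^kU_k\Big).$$

Take $\lambda=\varepsilon/\theta\le\sqrt n$, with $\varepsilon$ a small constant. The exponential factor is then $O(1)$. In the first factor there are two ranges:

- For $j\le e^4\kappa\xi=O(\sqrt n)$, we have $e^{4j^2/n}=O(1)$. These terms contribute $O(e^{\kappa\xi})$.
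- For larger $j\le n/2$, we have $e^{4j^2/n}\le e^{2j}$. The $j$-th term is at most $(e^3\kappa\xi/j)^j\le e^{-j}$.

By (6), $M(\lambda)=O(1)$. Since $M(\lambda)\ge\lambda w$, we conclude that $w=O(\theta)$.

**Step 3: the degree term.** For two edges $e,f$ of $K_n$ sharing a vertex,
$$(1-\delta)^2\,\mathbb E[h_eh_f]=\frac{\sigma^2+d^2-d}{(n-1)(n-2)}-\frac{d^2}{(n-1)^2}=\frac{\sigma^2-d+O(1/n)}{(n-1)(n-2)}.$$
There are $\Theta(n^3)$ such pairs, and the hypotheses give $|\sigma^2-d|\gtrsim1+\sigma^2$. Hence
$$w\ge W_2^{1/2}\gtrsim\frac{1+\sigma^2}{\sqrt n}.\tag{7}$$

**Step 4: $U_k^{1/k}=O(w)$.** Let
$$\Delta=\sum_u\deg(u)^2=n(\sigma^2+d^2),\qquad J=\frac m{2\sqrt\Delta}\asymp\sqrt{\frac n{1+\sigma^2}}.$$
Take $\lambda=\varepsilon/w$. If $\varepsilon$ is a small enough constant, then $M(\lambda)\le2$, and (7) gives $\lambda\le\sqrt n$ and $\kappa\xi\le J/2$.

Let $S\subseteq H$ be connected, with $k\ge2$ edges and $v$ vertices. We claim that
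$$\sum_T\kappa^{|T|}\pi(S\cup T)\ \ge\ \tfrac18\,\pi(S)\,e^{\kappa\xi-1-\sqrt v/2},\tag{8}$$
where $T$ ranges over matchings in $H$ that are vertex-disjoint from $S$.

If $\sqrt v>J$, the exponent is negative and the term $T=\varnothing$ suffices. So suppose $\sqrt v\le J$. By Cauchy–Schwarz, deleting any $v$ vertices from $H$ leaves at least
$$m'=m-\sqrt{v\Delta}=m\Big(1-\frac{\sqrt v}{2J}\Big)\ge \frac m2$$
edges. Two independent uniform surviving edges share a vertex with probability at most $\Delta/m'^2\le J^{-2}$. By a union bound, for each $j\le J$ at least $m'^j/2$ ordered matchings of size $j$ survive.

So there are at least $m'^j/(2\,j!)$ choices of $T$ with $j$ edges. For each of them, every embedding of $S$ into $H$ extends to $S\cup T$ in at least $(2m')^j/2$ ways. The left side of (8) is therefore at least
$$\frac{\pi(S)}4\sum_{j\le J}\frac{t^j}{j!},\qquad t=\frac{2\kappa m'^2}{n^2}.$$
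Since $t\le\kappa\xi\le J/2$, Markov's inequality for a Poisson variable shows that the sum is at least $e^t/2$. Moreover, for large $n$,
$$t=\kappa\xi\Big(1-\frac1n\Big)\Big(1-\frac{\sqrt v}{2J}\Big)^2\ge\kappa\xi-1-\frac{\sqrt v}2.$$
This proves (8).

The set $S\cup T$ determines $S$, its only component with more than one edge. Multiply (8) by $\kappa^k$, sum over $S$, and use $\sqrt v/2\le k$. With (6), this gives
$$(\kappa/e)^kU_k\lesssim e^{-\kappa\xi}Z(\kappa)\asymp M(\lambda)\le2 .$$
Hence $U_k^{1/k}=O(1/\kappa)=O(w)$, uniformly in $k$. Together with (7) and Step 2, this proves $w\asymp\theta$.

**Step 5: vertex-transitive graphs.** Let $H$ be vertex-transitive of fixed degree $d\ge2$. Let $S\subseteq H$ be connected, with $k$ edges and $v\le k+1$ vertices. Then
$$n\le\mathrm{inj}(S,H)\le nd^{v-1},\qquad (n/e)^v\le(n)_v\le n^v.$$
The set $S$ has at least $n/v$ images under $\mathrm{Aut}(H)$. Also, $H$ has at most $nC^k$ connected subgraphs with $k$ edges, where $C=C(d)$. Hence, uniformly in $k$,
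$$U_k^{1/k}\asymp\max_S\,n^{-(v(S)-2)/k}.$$
A two-edge path contributes $n^{-1/2}$, so $\theta\asymp n^{-\alpha}$. ∎

**The table.** Since $q=p+O(1/n)$, these thresholds for $q$ are also thresholds for $p$.

- For a perfect matching, $U_k=0$ for all $k\ge2$.
- For a Hamilton cycle, the minimum defining $\alpha$ is attained by a two-edge path.
- For a $K_r$-factor it is attained by $K_r$, because $(v-2)/\binom v2$ is nonincreasing over integers $v\ge3$.
- In the $\ell$-th power of a cycle, a subgraph on $3\le v<n/\ell$ vertices lies in the $\ell$-th power of a path. It has at most $3+\ell(v-3)\le\max(3,\ell)(v-2)$ edges. Larger subgraphs have at most $\ell v$ edges. Comparing with a triangle and with the whole graph gives $\alpha=1/\max(3,\ell)+O(1/n)$.

## 6. No single subgraph determines the threshold

By analogy with expectation thresholds, one might hope to replace the sum in (3) by its largest term. This fails by a power of $n$.

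**Proposition 13.** *Let $H$ be obtained by subdividing each edge of $K_a$ once, where $a=\lfloor n^{1/4}\rfloor$. In the standard model,*
$$\max_F\left(\frac{N(F,H)^2}{N(F,K_n)}\right)^{1/e(F)}=O(n^{-1/2}),\qquad\text{but}\qquad w(H)\gtrsim\frac{n^{-3/8}}{\sqrt{\log n}}.$$

*Proof.* We have $N(F,H)^2/N(F,K_n)\le\mathrm{inj}(F,H)^2(e/n)^{v(F)}$, and the right side is submultiplicative over components. So it suffices to bound it for connected $F$.

There are at most two choices for the side of $F$ that maps to the subdividing vertices. Suppose that side has $y_1$ vertices of degree one and $y_2$ of degree two, and the other side has $x$ vertices. Then $e(F)=y_1+2y_2$, and there are at most $a^{x+y_1}$ such embeddings. Moreover,
$$a^{2(x+y_1)}n^{-(x+y_1+y_2)}\le n^{-y_1/2-y_2}=n^{-e(F)/2}.$$
Since $v(F)\le2e(F)$, the first bound follows.

For the second, let $j=\lceil a\log n\rceil$. In the standard model, $W_{2j}$ is the sum of $\pi(S)$ over $S\subseteq H$ with $2j$ edges. Any union $S$ of $j$ subdivided edges has $\pi(S)\ge n^{-a-j}$. Therefore
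$$W_{2j}\ge\binom{\binom a2}{j}n^{-a-j}\ge\left(\frac{\binom a2}{e\,j\,n}\right)^j,$$
and so $w(H)\gtrsim\sqrt{a/(n\log n)}$. ∎
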